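\documentclass[10pt]{amsart}
\usepackage{amssymb,enumerate,hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\SP}{\mathsf{SP}}
\newcommand{\dd}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\til}{\widetilde}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\title[The Pachner complex in higher dimensions]{The Pachner complex in
higher dimensions: secondary polytopes and diffeomorphism groups}
\author{Claude}
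\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the homotopy type of the space of triangulations of a manifold
of dimension three or four. This space is the Pachner complex $\Xi$. Its
vertices are all combinatorial triangulations, its edges are Pachner moves,
and its higher cells come from point configurations and their secondary fans.

For $d\le 4$ we prove that $\Xi$ is the disjoint union of the spaces
$B\Diff(M)$ over smooth $d$-manifolds $M$. This also holds relative to a
triangulated boundary, compatibly with gluing. In dimension four the answer
differs from the PL one: the Pachner complex of the 4-ball has infinite $\pi_2$.

The main step holds in every dimension: generalized Voronoi diagrams on a
smooth manifold form a weakly contractible space. It follows that a
combinatorial higher topological quantum field theory, in any dimension,
defines characteristic classes of smooth fiber bundles.
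\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

State sums are topological invariants because of Pachner's theorem
\cite{Pachner}: two triangulations of a PL manifold are connected by local
moves from a finite list. Beck, Losev and Mnev \cite{BLM} proposed to relax
this invariance. In their higher topological quantum field theories (HTQFTs),
a move changes the state sum by a term which is exact for a differential $Q$.
One then has to record relations between moves, relations between relations,
and so on. The partition function becomes a cochain $Z$ on a ``Pachner
complex'' $\Xi$, with
\begin{equation}\label{eq:main}
(\delta+Q)Z=0 .
\end{equation}
What such a theory computes depends on the homotopy type of $\Xi$. For a
surface $\Sigma$ with boundary, it is conjectured in \cite[Section 6]{BLM}
that cells modeled on secondary polytopes \cite{GKZ} produce Zwiebach's moduli
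space, which has the homotopy type of $B\Diff_\dd(\Sigma)$.

Here we study the question in arbitrary dimension $d$. Our complex is built
as follows.
\begin{itemize}
\item Vertices are all combinatorial triangulations of closed $d$-manifolds.
No geometric or regularity condition is imposed on them.
\item Edges are Pachner moves.
\item Higher cells come from decompositions into convex polytopes, possibly
with ``floating points'' inside. The directions in which such a decomposition
can be refined form a product of secondary fans.
\end{itemize}
There is one difference from \cite{BLM}: a polytope remembers its point
configuration up to affine maps, and not only the chamber containing it. So
configuration spaces contribute cells as well. In each degree there are still
only finitely many kinds of local cells.

We work in the dual picture. A finite collection of functions $f_a$ on a smooth
manifold cuts it into regions according to which function is smallest. The
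dictionary is:

\begin{center}
\begin{tabular}{c|c}
\textbf{Pachner complex} & \textbf{Diagram on a smooth manifold}\\ \hline\hline
vertex of a triangulation & function $f_a$\\ \hline
$d$-simplex & point where $d+1$ functions are minimal\\ \hline
Pachner move & point where $d+2$ functions are minimal\\ \hline
point configuration & differentials of the minimal functions\\ \hline
secondary fan & unfolding by adding constants to the $f_a$
\end{tabular}
\end{center}

\subsection{Main results}
\begin{enumerate}[(i)]
\item For $d\le 4$ there is a weak equivalence
\[
\Xi\simeq\bigsqcup_{M}B\Diff(M),
\]
where $M$ runs over diffeomorphism classes of nonempty closed $d$-manifolds
(Corollary \ref{cor:main}). Thus the relations supplied by convex geometry are
complete in all degrees.
\item For every $d$, the admissible diagrams on a closed smooth $d$-manifold
form a weakly contractible space (Theorem \ref{thm:diagrams}). This gives a
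canonical homotopy class of maps $B\Diff(M)\to\Xi$.
\item Both results hold for manifolds with triangulated boundary, compatibly
with gluing (Theorem \ref{thm:boundary}, Proposition \ref{prop:gluing}). The
Pachner complex of the 3-ball is contractible. That of the 4-ball has infinite
$\pi_2$, although the PL homeomorphisms of a ball relative to its boundary form
a contractible group (Example \ref{ex:balls}).
\item In every dimension, an algebra over the local cells defines a solution
of \eqref{eq:main}, and hence cohomology classes of $B\Diff_\dd(M)$
(Corollary \ref{cor:htqft}).
\end{enumerate}
For $d\ge5$ we obtain a map and do not claim an equivalence. For $d=2$ we obtain
the homotopy type predicted in \cite{BLM}, but for our complex; we prove nothing
about the version which remembers only chambers.

\subsection{Earlier work}
Pachner's theorem, with its relative version \cite{Casali}, computes $\pi_0\Xi$.
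For surfaces with a fixed set of vertices, flips are governed by the cell
decompositions of moduli spaces \cite{Harer,Penner}. Spaces of triangulations
with a fixed number of simplices, and associated groups, are studied in
\cite{FMN}. The closest result we know in higher dimensions is N.~Mn\"ev's
theorem \cite{Mnev}: combinatorial manifolds of type $M$ and their assemblies
form a category with classifying space $B\mathrm{PL}(M)$. Its morphisms are
arbitrary aggregations and are not drawn from a finite list of local moves.

Result (ii) is an analog for triangulations of the contractibility of the space
of framed functions \cite{Igusa,Lurie,EM}. For Morse theory of a minimum of
smooth functions see \cite{GR,vMS}. A dense generic net in a Riemannian manifold
need not have a Delaunay triangulation \cite{BDGM}. Repairing this by perturbing
the points one at a time is the method of \cite{BDG}, in the spirit of Thurston's
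jiggling \cite{Thurston}. We use that method in families, and alongside a
diagram which is already present. Section \ref{sec:smoothing} follows the
classical smoothing of triangulations skeleton by skeleton, cf.\ \cite{Munkres},
and rests on the theorems of Smale \cite{Smale} and Hatcher \cite{Hatcher}.

\section{Warm up: diagrams of affine functions}

Fix $d\ge1$. For a finite set $A\subset\NN$ put
$\TT^A=\RR^A/\RR(1,\dots,1)$. The \emph{active set} of $u\in\TT^A$ is the set of
indices $a$ at which $u_a$ is smallest.

Let $|A|\ge d+1$. Consider affine functions $u_a(z)=\langle p_a,z\rangle+h_a$ on
$\RR^d$, where the points $p_a$ are in general position. They trace out a
$d$-dimensional affine subspace $L\subset\TT^A$. Let $N_A$ be the manifold of all
such subspaces, and $R_A\subset N_A$ the submanifold of those containing $0$.
Then $R_A$ is the space of configurations $(p_a)$ in general position modulo
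affine maps. Passing from $L$ to its direction makes $N_A$ a vector bundle over
$R_A$ of rank $|A|-d-1$. Its fiber is the space of heights $(h_a)$ modulo affine
functions.

The decomposition of $L$ by active sets is a weighted Voronoi diagram. It is dual
to the regular subdivision of $\mathrm{Conv}(p)$ given by the heights. The
\emph{pieces} of this subdivision are the active sets $B$ with $|B|\ge d+1$. For a
piece $B$, the projection $L_B\in N_B$ of $L$ lies in $R_B$ and is the
configuration $(p_b)_{b\in B}$. If $L\notin R_A$, every piece is a proper subset
of $A$. The decomposition of a fiber of $N_A$ according to the subdivision is the
secondary fan, that is, the normal fan of the secondary polytope \cite{GKZ}. By
general position, each proper face of $\mathrm{Conv}(p)$ is a simplex containing
no other point of the configuration.

\begin{example}\label{ex:move}
If $|A|=d+2$, a configuration is determined by its affine dependence. So the
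components of $R_A$ are contractible and correspond to Radon partitions
$A=A_+\sqcup A_-$. The two directions in the fiber of $N_A$ give the two sides
$A_+*\dd A_-$ and $\dd A_+*A_-$ of a Pachner move.
\end{example}

\section{The Pachner complex}

\subsection{Marked complexes and their families}

\begin{definition}
A \emph{marked complex} is a nonempty finite set $\alpha$ of finite subsets
$A\subset\NN$ with $|A|\ge d+1$, called pieces, together with configurations
$p_A\in R_A$, such that:
\begin{enumerate}[(a)]
\item for distinct pieces, $A\cap A'$ is empty or is the vertex set of a proper
face of both $\mathrm{Conv}(p_A)$ and $\mathrm{Conv}(p_{A'})$;
\item after gluing the polytopes along these simplices, the link of each proper
face $B$ is homeomorphic to $S^{d-|B|}$.
\end{enumerate}
The set $\alpha$ is the \emph{type} of the marked complex.
\end{definition}

For $d\le4$, condition (b) says that the glued space is a closed PL manifold. If
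all pieces have $d+1$ elements, a marked complex is simply a triangulation with
vertices labeled by natural numbers.

The type determines the boundary complex $\dd A$ of each piece, since the facets
are the $d$-subsets lying in two pieces. Hence the marked complexes of type
$\alpha$ form a product $R_\alpha$ of unions of components of the $R_A$. Let
$N_\alpha\to R_\alpha$ be the product of the bundles $N_A$. A point
$(L_A)\in N_\alpha$ defines a new marked complex, its \emph{refinement}, by
replacing each piece by the pieces of $L_A$. A proper refinement replaces some
pieces by smaller ones. So we can, and do, well-order the types in such a way
that proper refinements of $\alpha$ come before $\alpha$.

\begin{definition}
A \emph{family} over a smooth manifold $X$ assigns to each $x\in X$ a marked
complex $\alpha_x$, and to each of its pieces $A$ a germ at $x$ of a smooth map
$L_A\colon X\to N_A$ with $L_A(x)=p_A$. For $x'$ near $x$, the complex
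$\alpha_{x'}$ must be the refinement given by the $L_A(x')$, and its germs must be
the projections of the $L_A$. Families form a sheaf $\Xi$ on the category of
smooth manifolds.
\end{definition}

A sheaf $\mathcal F$ on manifolds has a homotopy type, that of the simplicial set
of its sections over the extended simplices $\{\sum t_i=1\}\subset\RR^{k+1}$. We
use the same letter for both. The \emph{Pachner complex} is the homotopy type of
$\Xi$. We need three general facts. The homotopy groups of $\mathcal F$ are
concordance classes of based sections over spheres \cite[Section 2.4]{MW}. A
manifold, viewed as a sheaf, has its usual homotopy type \cite{BBP}.
Sheafification does not change the homotopy type of a presheaf \cite{Pavlov}.

We say ``near $Y$'' for ``over some neighborhood of $Y$.'' Call a map of sheaves
\emph{soft} if it has the following property: for compact sets
$Y\subset K\subset X$ and a section of the target over $X$, any lift near $Y$
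extends to a lift near $K$. By the first fact, a soft map is a weak equivalence.

\subsection{Cell structure}

\begin{proposition}\label{prop:cells}
$\Xi$ is weakly equivalent to a CW complex with the following properties.
\begin{enumerate}[(i)]
\item Each possible piece $(A,\dd A)$ has a finite set of ``local cells,'' of
dimension at least $|A|-d-1$, depending only on $(A,\dd A)$ up to
order-preserving relabeling. The cells of $\Xi$ are the products
$\prod_{A\in\alpha}e_A$ of local cells, over all types $\alpha$.
\item A local cell $e_A$ is attached to such products for decompositions of $A$
with boundary $\dd A$. A product is attached by the product of these maps.
\item The $0$-cells are the triangulations and the $1$-cells are the Pachner moves.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Xi_{<\alpha}\subset\Xi_{\le\alpha}$ be the subsheaves of families involving
only types $<\alpha$, respectively $\le\alpha$. Refinement gives a family over
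$N_\alpha$, and hence a square
\[
\begin{array}{ccc}
N_\alpha\setminus R_\alpha&\longrightarrow&N_\alpha\\
\downarrow&&\downarrow\\
\Xi_{<\alpha}&\longrightarrow&\Xi_{\le\alpha}.
\end{array}
\]
A germ of a family at a point of type $\alpha$ is the same as a germ of a map to
$N_\alpha$ sending that point into $R_\alpha$. So the square is a pushout on
stalks. Its top arrow is injective and sheafification preserves homotopy types,
so it is a homotopy pushout. Thus $\Xi$ is built by attaching the disk bundles of
the $N_\alpha$ along their sphere bundles. The spaces $R_A$ are semialgebraic, so
they have finite CW models, and we take a point for each contractible component.

It remains to choose the attaching maps locally, which we do by induction on
$|A|$. Consider the sheaf of families of decompositions obtained from the single
piece $(A,\dd A)$ by repeatedly refining and moving configurations. It is built
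from the same kind of squares. The pair $(N_\alpha,N_\alpha\setminus R_\alpha)$ is
the product of the corresponding pairs for the pieces of $\alpha$. Hence products
of the cells already chosen form a model for the subsheaf of proper refinements
of $A$. Lift the attaching map for $A$, up to homotopy, to a cellular map into
this model; do this once for each order type of $(A,\dd A)$. The same products
then form a model for $\Xi$. Part (iii) follows from Example \ref{ex:move}.
\end{proof}

\section{Diagrams on smooth manifolds}\label{sec:diagrams}

\subsection{Admissible diagrams}
Let $E\to X$ be a smooth bundle of nonempty closed $d$-manifolds, with an
auxiliary fiberwise metric. We write $D$ and $\nabla^2$ for the fiberwise
differential and Hessian.

A \emph{diagram} on $E$ is a collection of smooth functions $f_a$, $a\in\NN$,
called \emph{sites}. Each is defined on an open subset, and the sets
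\[
V_a=\{f_a=F\},\qquad F=\min_a f_a,
\]
must form a locally finite closed cover of $E$. Only the germ of $f_a$ along
$V_a$ is retained. Over a compact set of parameters we can therefore represent a
diagram by finitely many globally defined sites, and we do so when convenient. Put
\[
A(y)=\{a: y\in V_a\},\quad V_B=\{y:A(y)\supset B\},\quad S_B=\{y:A(y)=B\}.
\]
The sites in $A(y)$ are \emph{active} at $y$. For a vector of coefficients $\mu$
write
\[
\ell_\mu=\sum\mu_af_a,\qquad \bar\mu=\sum\mu_a,\qquad |\mu|=\sum|\mu_a|.
\]
A \emph{multiplier} at $y$ is a vector $\lambda$, supported on at most $d+1$
elements of $A(y)$, with $\bar\lambda=1$ and $D\ell_\lambda(y)=0$.

Let $1\le|B|\le d+1$. A point $y\in V_B$ is a \emph{center} of $B$ if it has a
multiplier with $\lambda_a\le0$ for $a\notin B$ and
$|B\cup\operatorname{supp}\lambda|\le d+1$.

\begin{definition}
A diagram is \emph{convex} if:
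\begin{itemize}
\item[(G)] at each $y$, any $d+1$ or fewer of the covectors $Df_a(y)$,
$a\in A(y)$, are affinely independent;
\item[(H)] $\nabla^2\ell_\lambda(y)$ is positive definite for every multiplier
$\lambda$ at $y$;
\item[(U)] each $B$ has at most one center in each fiber.
\end{itemize}
It is \emph{admissible} if in addition:
\begin{itemize}
\item[(L)] each $y\in E$ with $|A(y)|>d+1$ has a neighborhood on which the map
$(f_a)_{a\in A(y)}$ to $\TT^{A(y)}$ takes every fiber into a $d$-dimensional affine
subspace.
\end{itemize}
\end{definition}

The model is $f_a=|z-p_a|^2+h_a$ on $\RR^d$. By (G) and (L), the decomposition
given by an admissible diagram is locally that of a collection of affine
functions. For such a diagram, if $\bar\mu=0$ and $D\ell_\mu(y)=0$, with $\mu$
supported in $A(y)$, then $\ell_\mu$ is constant near $y$ in the fiber. Therefore:
\begin{equation}\label{eq:gamma}
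\begin{gathered}
\text{all $\nu\in\RR^{A(y)}$ with $\bar\nu=1$ and $D\ell_\nu(y)=0$}\\
\text{give the same positive definite form }\nabla^2\ell_\nu(y).
\end{gathered}
\end{equation}

Let $\MM$ be the sheaf of bundles $E\to X$, and $\BB$ the sheaf of bundles with an
admissible diagram. To obtain sheaves of sets, take $E$ embedded in
$X\times\RR^\infty$; embeddings always extend, so we ignore them. As usual,
$\MM\simeq\bigsqcup_M B\Diff(M)$.

\subsection{Centers}
In the next two lemmas the base is a point. Assume (G), and put
\[
C_B(y)=\{v: Df_b(v)=\min_{a\in A(y)}Df_a(v)\text{ for all }b\in B\}.
\]
By the Farkas and Carath\'eodory lemmas, $y\in V_B$ is a center of $B$ exactly when
$Df_b\ge0$ on the cone $C_B(y)$, for $b\in B$.

\begin{lemma}\label{lem:centers}
(a) Every local minimum of $F$ on $V_B$ is a center of $B$. In particular, (U)
implies that $V_B$ is connected.

(b) Let $y$ be a center of $B$ with multiplier $\lambda$. If
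$\nabla^2\ell_\lambda>0$ on a convex ball $U$ containing $y$, then $y$ is the
unique minimum of $F$ on $V_B\cap U$.
\end{lemma}

\begin{proof}
(a) Let $0\ne v\in C_B(y)$, and let $B'\supset B$ be the set of active sites
minimizing $Df_a(v)$. Their differentials lie in a hyperplane, so $|B'|\le d$ and
they are affinely independent. Hence $v$ is tangent to a curve along which these
sites stay equal. For small positive time the curve lies in $V_B$. So
$Df_b(v)\ge0$.

(b) On $V_B$ we have $\ell_\lambda=F+\sum\lambda_a(f_a-F)\le F$, with equality at
$y$. Also $y$ is the unique minimum of $\ell_\lambda$ on $U$.
\end{proof}

\begin{lemma}\label{lem:stable}
(a) Let $f$ be convex and let $f^n\to f$ in $C^1$. For large $n$, the $f^n$ satisfy
(G), and their multipliers are bounded by a constant $C_0$ which is locally
uniform in $f$. Suppose also that
$\nabla^2\ell^n_\lambda\ge\nabla^2\ell_\lambda-o(1)$, uniformly over $\bar\lambda=1$,
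$|\lambda|\le C_0$. Then $f^n$ is convex for large $n$.

(b) Let $f^t$ be a smooth path of diagrams satisfying (G) and (H), such that the
sets $V^t_B$ are nondecreasing in $t$. If $B$ has two centers at time $t_0$, it has
two centers at all later times. The same holds with ``two centers'' replaced by
``a center.''
\end{lemma}

\begin{proof}
(a) For large $n$, active sets of $f^n$ near $y$ are contained in $A(y)$. This
gives (G) and the bound. Let $\lambda_n$ be multipliers at points $y_n\to y$. A
subsequence converges to a multiplier $\lambda$ at $y$. The Hessian of
$\ell_\lambda$ is positive on a ball about $y$, and hence so is that of
$\ell^n_{\lambda_n}$. This gives (H). Limits of centers are centers, and by Lemma
\ref{lem:centers}(b) two distinct centers cannot converge to the same point. This
gives (U).

(b) By the same argument, the set of times with two centers is closed. A center
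$y$ at time $t_0$ is the unique minimum of $F^{t_0}$ on $V_B^{t_0}\cap U$, for a
small closed ball $U$ about $y$. For $t>t_0$ the set $V_B^t\cap U$ contains $y$, so
the minima of $F^t$ on it tend to $y$ as $t\to t_0$. For $t$ close to $t_0$ they
are local minima on $V_B^t$, hence centers. Our closed set thus contains a right
neighborhood of each of its points.
\end{proof}

\subsection{Moving the centers into the interior}
The \emph{pieces} of a diagram in a fiber are its active sets with at least $d+1$
elements. By (U), each occurs at a single point of the fiber, which we call a
\emph{node}. A diagram has \emph{constant type} if all fibers have the same pieces.

A diagram is \emph{centered} if, whenever $0$ lies in the affine span of the
$Df_a(y)$, $a\in A(y)$, it lies in the relative interior of their convex hull. In
that case $y$ is not a center of any $B$ spanning a proper face of the hull.
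Indeed, an affine function which vanishes on this face and is positive on the
other $Df_a(y)$ would be both positive and nonpositive at $0$.

\begin{lemma}\label{lem:centering}
Let $f$ be admissible and of constant type over a compact set. There is a smooth
path of functions $\psi_s$, starting at $0$, such that all diagrams $(f_a+\psi_s)$
are admissible and the last one is centered.
\end{lemma}

\begin{proof}
Put $\til F=-\hbar\log\sum_a e^{-f_a/\hbar}$ and $w_a=e^{(\til F-f_a)/\hbar}$. Then
$\sum w_a=1$ and
\[
D\til F=\sum w_aDf_a,\qquad
\nabla^2\til F=\sum w_a\nabla^2f_a-\hbar^{-1}\mathrm{Cov}_w(Df),
\]
where the covariance is positive semidefinite. If $y_n\to y$ and $\hbar_n\to0$,
every limit of the weights $w(y_n)$ is supported in $A(y)$. Let
$f^s_a=f_a-s\til F$. This changes neither the sets $V_B$ nor conditions (G), (L).

\emph{$f^s$ is centered for $s$ close to $1$ and $\hbar$ small.} Take $s_n\to1$,
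$\hbar_n\to0$, and points $y_n\to y$ with active set $B$, such that
$q_n=s_nD\til F(y_n)$ lies in the affine span of the $Df_b(y_n)$, $b\in B$. Pass to
a subsequence with $w(y_n)\to w$. The weights $w_b$, $b\in B$, are equal, and
$q=\sum w_aDf_a(y)$ lies in the affine span of the $Df_b(y)$. Since the type is
constant, $B$ is either $A(y)$ or the vertex set of a face of the convex hull of
the $Df_a(y)$, $a\in A(y)$. In both cases $w$ must be supported in $B$. So $q$ is
the barycenter of the $Df_b(y)$, and $q_n$ is interior for large $n$. This proves
the claim. Fix such a value $s_1<1$.

\emph{$f^s$ is admissible for $0\le s\le s_1$ and $\hbar$ small.} Let $\lambda$ be a
multiplier for $f^s$ at $y$. It is bounded, by (G). The vector
$\nu=(\lambda-sw)/(1-s)$ is then bounded, and satisfies $\bar\nu=1$ and
$D\ell_\nu(y)=0$. The formula for $\nabla^2\til F$ gives
\[
\nabla^2\ell^s_\lambda(y)\ge(1-s)\nabla^2\ell_\nu(y).
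\]
As $\hbar\to0$, every limit of such pairs $(y,\nu)$ is of the kind considered in
\eqref{eq:gamma}. So (H) holds for small $\hbar$. Condition (U) follows from Lemma
\ref{lem:stable}(b), with $t=-s$.
\end{proof}

\subsection{The dual complex}

\begin{proposition}\label{prop:dual}
The pieces $A(y)$ of an admissible diagram on $M$, with the configurations
$(Df_a(y))$, form a marked complex homeomorphic to $M$. This construction defines
a map of sheaves $\BB\to\Xi$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:centering} we may assume that the diagram is centered. Suppose
that $V_B$ has more than one point. It is connected, so it has no isolated point.
By the local affine model, $B$ spans a proper face at each node in $V_B$; this
proves condition (a) for a marked complex. The model also shows that $V_B$ is a
topological manifold of dimension $j=d+1-|B|$ with interior $S_B$.

No point $y\in\dd V_B$ is a center of $B$. So there is a vector in the relative
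interior of $C_B(y)$ along which $F$ decreases. The only critical point of $F$ on
$S_B$ is the center $c$, which is a nondegenerate minimum. By a partition of unity
we obtain a vector field $\xi$ on $V_B$ such that
\begin{equation}\label{eq:xi}
\begin{gathered}
\text{$\xi$ points strictly inward along $\dd V_B$, \ $\xi F<0$ away from $c$,}\\
\text{and $-\xi$ is the Euler field in a chart centered at $c$.}
\end{gathered}
\end{equation}
Its flow shows that $\dd V_B$ is homeomorphic to $S^{j-1}$ and that $V_B$ is the
cone on it. So the sets $V_B$ form a regular cell decomposition of $M$. Its poset is
opposite to the poset of faces of the glued polytopes. Comparing order complexes,
the glued space is homeomorphic to $M$ and the link of $B$ to $\dd V_B$.

In a family, (L) provides germs $L_A$ at each node. Nodes in nearby fibers are
close to the given nodes, so they are those of the affine models $L_A(x')$.
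\end{proof}

\section{Diagrams exist and are unique up to homotopy}

\begin{thm}\label{thm:diagrams}
For every $d$, the forgetful map $\BB\to\MM$ is soft. In particular, the admissible
diagrams on a closed smooth manifold form a weakly contractible space.
\end{thm}

We first show that condition (L) can always be restored. Then we extend a given
family by letting the sites of a fine net gradually replace its sites.

\subsection{Linearization}

\begin{lemma}\label{lem:linear}
Let $Y\subset K$ be compact. Let $f$ be a convex diagram near $K$ which is
admissible near $Y$. Then there is an admissible diagram near $K$ which agrees with
$f$ near $Y$.
\end{lemma}

\begin{proof}
Work over a compact neighborhood of $K$. Let $\mathcal N$ be the compact set where
(L) fails. Among the active sets at its points choose one of maximal size,
$A=\{a_0,a_1,\dots\}$. The compact set $\mathcal N_A=\mathcal N\cap V_A$ has at most
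one point in each fiber. The functions $z_i=f_{a_i}-f_{a_0}$, $1\le i\le d$, are
fiberwise coordinates on a neighborhood of $\mathcal N_A$ in which only sites of
$A$ are active.

For $a\in A$, let $r_a$ be $f_a-f_{a_0}$ minus its first order Taylor polynomial at
$z=0$. For other $a$ put $r_a=0$. Choose cutoff functions $\beta(z)$ and $\chi(z)$
equal to $1$ near $0$, with $\beta$ supported in the unit ball. Choose a cutoff
$\rho(x)$ equal to $1$ near the image of $\mathcal N_A$ and to $0$ near $Y$. We take
$\rho\chi$ supported in our neighborhood. For small $t>0$ set
\[
f_a'=f_a+\rho(x)\Big(-\beta(z/t)\,r_a+\Lambda t\,\chi(z)\sqrt{t^2+|z|^2}\Big).
\]
As $t\to0$, $f'\to f$ in fiberwise $C^1$. The first added term is supported in
$|z|\le t$, and its second derivatives are bounded independently of $t$. The second
term is common to all sites. Its Hessian in the coordinates $z$ is at least
$\Lambda/3$ on $|z|\le t$, and at least $-O(\Lambda t)$ everywhere. Choose $\Lambda$
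large and then $t$ small. By Lemma \ref{lem:stable}(a) and compactness, $f'$ is
convex.

The set $V_A$ has not changed. Near $\mathcal N_A$ the differences of the sites of
$A$ are now affine in $z$. Near any other point of $V_A$ in the chart, the $r_a$
vanish. So (L) holds along $V_A$. Any new failure of (L) has active set properly
contained in $A$. Thus the procedure terminates after finitely many steps.
\end{proof}

\subsection{Proof of Theorem \ref{thm:diagrams}}
Cover $K$ by finitely many small compact sets and extend over one at a time. This
reduces us to $E=\RR^k\times M$. Fix a metric on $M$. Let the given diagram be
defined near a compact neighborhood $X_0$ of $Y$, and call its sites \emph{old}. By
Lemma \ref{lem:linear} it suffices to construct a convex extension. We use two small
numbers, $\eta$ and $\ep$, chosen in this order. Constants denoted by $C$ depend on
neither.

\medskip\noindent\textbf{Step 1: the old sites.}
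On the closed subset of $X_0\times M$ where multipliers exist, \eqref{eq:gamma}
defines a positive form $\gamma$. It is continuous, because multipliers are bounded
and their limits are multipliers. Extend it to a continuous field of positive forms
on all the fibers.

Let $I$ be a set of at most $d+1$ old sites. There is a constant $C_\eta$ such that,
on a neighborhood of $V_I\cap(X_0\times M)$, every $\mu\in\RR^I$ satisfies
\begin{align}
|\mu|&\le C\big(|\bar\mu|+|D\ell_\mu|\big),\label{eq:old1}\\
|\nabla^2\ell_\mu-\bar\mu\gamma|&\le\eta|\mu|+C_\eta|D\ell_\mu|.\label{eq:old2}
\end{align}
The first inequality is (G). At points of $V_I$, the left side of the second
vanishes whenever $D\ell_\mu$ does. So it follows by compactness of the unit sphere
in $\RR^I$.

\medskip\noindent\textbf{Step 2: the new sites.}
They are indexed by pairs $j=(n,c_j)$. Here $n$ runs over the points of the lattice
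$\ep^2\mathbb Z^k$ within distance $1$ of $K$, and $c_j$ over a maximal
$\ep$-separated subset of $M$. Let $U_j$ be the open cube of side $2\ep^2$ centered at
$n$. Choose a smooth function $w_j\ge0$ on $U_j$ which vanishes on the concentric
cube of side $\ep^2$ and is at least $1$ near $\dd U_j$. Put
\[
f_j(x,y)=\tfrac12\gamma_{(n,c_j)}(u,u)+\zeta_j(u)+w_j(x),\qquad u=\exp_{c_j}^{-1}(y).
\]
The covectors $\zeta_j\in T^*_{c_j}M$, of norm at most $\ep$, are chosen in Step 4.
The new sites receive unused labels.

Near $K$, the minimum $G$ of the new sites satisfies $|G|\le C\ep^2$. So there is a
constant $\sigma$, independent of $\eta$, $\ep$ and the $\zeta_j$, such that $f_j=G$
is possible only within distance $\sigma\ep$ of $c_j$. We take as the domain of $f_j$
the product of $U_j$ with the ball of radius $4\sigma\ep$. On this domain, $Df_j$ does
not depend on $x$, and
\begin{equation}\label{eq:new}
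|Df_j|\le C\ep,\qquad \nabla^2f_j=\gamma+o(1)\ \text{ as }\ep\to0,\qquad
Df_j(c_j)=\zeta_j .
\end{equation}

Choose a smooth function $\tau(x)$ with $\tau>\max F+1$ near $Y$, and with
$\tau<\min F-1$ outside a compact subset of the interior of $X_0$. Our diagram
consists of the old sites over the interior of $X_0$ and the functions $f_j+\tau$. It
is defined near $K$ and agrees with the old diagram near $Y$. The estimates below
involve only fiberwise derivatives, so they hold for every value of $\tau$.

\medskip\noindent\textbf{Step 3: sites which may be active together.}
Let $B=I\sqcup J$ consist of old sites $I$ and new sites $J\ne\emptyset$, with
$|B|\le d+1$. Call $B$ a \emph{cluster} if there is a point $(x_B,y_B)$ such that:
\begin{itemize}
\item $x_B\in U_j$ and $\mathrm{dist}(y_B,c_j)\le\sigma\ep$ for all $j\in J$;
\item if $I\ne\emptyset$, the point lies in the old set $V_I\cap(X_0\times M)$.
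\end{itemize}
Any $d+1$ or fewer simultaneously active sites, not all old, form a cluster. The
clusters do not depend on the $\zeta_j$. Each new site belongs to at most $C$
clusters, by a packing bound. Put
\[
\Omega_B=\bigcap_{j\in J}U_j\times\mathrm{Ball}(c_j,3\sigma\ep).
\]
This is a product of convex sets. For each $j\in J$ it contains
$\{x_B\}\times\mathrm{Ball}(c_j,\sigma\ep)$.

For $\mu\in\RR^B$, the old part of $D\ell_\mu$ has norm at most
$|D\ell_\mu|+C\ep|\mu|$. So for small $\ep$, \eqref{eq:old2} and \eqref{eq:new} give
\begin{equation}\label{eq:key}
|\nabla^2\ell_\mu-\bar\mu\gamma|\le2\eta|\mu|+C_\eta|D\ell_\mu|
\qquad\text{on }\Omega_B .
\end{equation}
Suppose that $\bar\mu=0$. Integrate \eqref{eq:key} along a geodesic of length at most
$6\sigma\ep$. A change of $x$ within $\Omega_B$ changes $D\ell_\mu$ by at most
$C\ep^2|\mu|$. Hence, for small $\ep$ and all $\omega,\omega'\in\Omega_B$,
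\begin{equation}\label{eq:spread}
|D\ell_\mu(\omega')|\ge\tfrac12|D\ell_\mu(\omega)|-13\sigma\eta\ep|\mu| .
\end{equation}

\medskip\noindent\textbf{Step 4: general position.}
Order the new sites, and choose the $\zeta_j$ in this order. For each cluster $B$
with $|B|\ge2$ whose last new site is $j$, consider the affine span of the covectors
$Df_a(x_B,c_j)$, $a\in B\setminus j$. These are at most $C$ proper affine subspaces
of $T^*_{c_j}M$. By comparing volumes, we can choose $\zeta_j$ at distance at least
$\kappa\ep$ from all of them, where $\kappa>0$ is independent of $\eta$ and $\ep$.

We claim that there are constants $\theta_1\ge\dots\ge\theta_{d+1}>0$, independent of
$\eta$ and $\ep$, with the following property. If $13\sigma\eta\le\theta_{d+1}$ and
$\ep$ is small, then every cluster $B$ of size $b$ satisfies
\begin{equation}\label{eq:gp}
|D\ell_\mu|\ge\theta_b\,\ep\,|\mu|\quad\text{on }\Omega_B,
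\qquad\text{for all $\mu\in\RR^B$ with }\bar\mu=0 .
\end{equation}
For $b=1$ there is nothing to prove. In general, let $j$ be the last new site of $B$,
and evaluate at $\omega=(x_B,c_j)$. The choice of $\zeta_j$ gives
\[
|D\ell_\mu|\ge\kappa\ep|\mu_j|.
\]
If $B\setminus j$ consists of old sites, \eqref{eq:old1} gives
$|\mu|\le C(|\mu_j|+|D\ell_\mu|)$. Otherwise $B\setminus j$ is a cluster and contains a
new site $j'$. Move the coefficient $\mu_j$ from $j$ to $j'$. The resulting vector
$\mu'$ satisfies, by induction,
\[
\theta_{b-1}\ep|\mu'|\le|D\ell_{\mu'}|\le|D\ell_\mu|+C\ep|\mu_j|,
\qquad |\mu|\le|\mu'|+2|\mu_j| .
\]
In both cases $|D\ell_\mu(\omega)|\ge4\theta_b\ep|\mu|$, where $\theta_b$ depends only
on $\theta_{b-1}$, $\kappa$ and $C$. Now \eqref{eq:spread} yields \eqref{eq:gp}.

\medskip\noindent\textbf{Step 5: the diagram is convex.}
For sets of old sites, (G) and (H) are inherited from the old diagram. For other
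sets, (G) follows from \eqref{eq:gp}.

Let $\lambda$ be a multiplier supported in an active cluster $B'$, and let
$j\in B'$ be a new site. Subtract $1$ from $\lambda_j$ and apply \eqref{eq:gp} and
\eqref{eq:new}. This gives $|\lambda|\le C$. Second derivatives of the sites are
bounded, so $|D\ell_\lambda|\le C\ep$ throughout the corresponding fiber of
$\Omega_{B'}$. By \eqref{eq:key},
\[
|\nabla^2\ell_\lambda-\gamma|\le C\eta+CC_\eta\ep
\]
on that fiber. This is small if we choose first $\eta$ and then $\ep$ small. Thus
$\nabla^2\ell_\lambda>0$ there, which proves (H).

Now let $B$ contain a new site $j$, and let $y$ be a center of $B$ with multiplier
$\lambda$. Apply the preceding paragraph to $B'=B\cup\operatorname{supp}\lambda$. In
the fiber of $y$, the set $V_B$ lies in $\mathrm{Ball}(c_j,\sigma\ep)$, where
$\nabla^2\ell_\lambda>0$. By Lemma \ref{lem:centers}(b), $y$ is the unique minimum of
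$F$ on $V_B$. This proves (U) for $B$.

Finally, let $B$ consist of old sites. Fix $x$ and increase $\tau$. The set $V_B$
grows, and eventually the diagram is the old one. By Lemma \ref{lem:stable}(b), $B$
has at most one center. This completes the proof. \qed

\section{Smoothing families of marked complexes}\label{sec:smoothing}

\begin{thm}\label{thm:smoothing}
For $d\le4$, the map $\BB\to\Xi$ is soft.
\end{thm}

We use the following results, valid for $n\le3$. A smooth manifold homeomorphic to
$S^n$ or $D^n$ is diffeomorphic to it, see \cite{Munkres}. The inclusion
$O(n+1)\to\Diff(S^n)$ is a homotopy equivalence, and $\Diff_\dd(D^n)$ is contractible
\cite{Smale,Hatcher}.

\subsection{Families of constant type}

\begin{lemma}\label{lem:constant}
Let $d\le4$, and consider the family given by a smooth map $p\colon X\to R_\alpha$.
For compact $Y\subset K\subset X$, any lift to $\BB$ near $Y$ extends near $K$.
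\end{lemma}

\begin{proof}
Apply the deformation of Lemma \ref{lem:centering}, letting $s$ increase as one moves
away from $Y$. This does not affect the image in $\Xi$. It reduces us to the case
where the given lift is centered.

We construct the bundle and its diagram near the union $E_j$ of the sets $V_B$ of
fiber dimension at most $j$, by induction on $j$. Near $Y$ everything is to agree
with the given lift. Conditions (G), (H), (L) and centeredness are to hold along
$E_j$.

\emph{Nodes.} For a piece $A$, take the vector bundle with fiber
$p_A(x)\subset\TT^A$. Let $u_a$ be the coordinates on $\TT^A$, normalized to have sum
zero, and put $f_a=u_a+\phi$. We need $-D\phi(0)$ to be interior to the convex hull of
the $Du_a$, and $\nabla^2\phi(0)>0$ in linear coordinates. These conditions are convex
and can be met. So $\phi$ extends from $Y$ by a partition of unity.

\emph{The boundary of a stratum.} Let $B$ be a face of $\alpha$ with $|B|=d+1-j$,
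$j\ge1$. The part of $V_B$ constructed so far is a neighborhood of $\dd V_B$. The
latter is a union of smaller cells and, as in Proposition \ref{prop:dual}, is
homeomorphic to the link of $B$. So it is a $(j-1)$-sphere.

Since the diagram is centered, there is a field $\xi$ on this neighborhood which
points strictly inward and satisfies $\xi F<0$. Near $Y$ we take $\xi$ defined on all
of $V_B$, as in \eqref{eq:xi}. Smoothing the flow time from $\dd V_B$ gives a
hypersurface $\Sigma\subset S_B$, close to $\dd V_B$, which meets each flow line once
and transversally. It is a bundle of smooth $(j-1)$-spheres.

\emph{Filling the stratum.} Near $Y$, the flow identifies the region enclosed by
$\Sigma$ with a star-shaped domain in the vector bundle $H$ of tangent spaces to $S_B$
at the centers. In particular, it identifies $\Sigma$ with the sphere bundle of $H$.
Since $j\le4$, we have $\Diff(S^{j-1})\simeq O(j)$. So $H$ and this identification
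extend near $K$, and so does the star-shaped domain. Glue this domain in along
$\Sigma$, matching $-\xi$ with the Euler field. Extend $F$ so that it increases
strictly along rays, with nonzero derivative, and has a nondegenerate minimum at $0$.
In each fiber such extensions form a nonempty convex set, so this can be done relative
to $Y$.

\emph{Thickening the stratum.} Where the diagram is already defined, the map
$(f_b)_{b\in B}$ to $\TT^B$ is a fiberwise submersion near $S_B$, with zero set $S_B$.
Near $\Sigma$ and near $Y$, choose a tubular neighborhood in which this map is the
projection $S_B\times\TT^B\to\TT^B$. Use it to attach the product of the new disk with
a small ball in $\TT^B$. Put $f_b=u_b+\phi$, where $\phi$ extends $F|_{S_B}$.

On $S_B$, multipliers occur only at the center. There we need $-D\phi$ to lie in the
relative interior of the convex hull of the $Du_b$, and the Hessian of $\phi$ in
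product coordinates to be positive. These conditions are again convex, and can be met
by adding linear and quadratic terms in $u$. This completes the induction step.

At the end, $E_d$ is a bundle of closed manifolds with a centered diagram dual to
$(\alpha,p)$. A face $B$ has exactly one center. For any other $B$, the set $V_B$ is at
most a single node in each fiber, by condition (a) for a marked complex. So (U) holds.
\end{proof}

\subsection{Proof of Theorem \ref{thm:smoothing}}
Take a family over $X$ with a lift near $Y$. Finitely many types
$\alpha_1>\dots>\alpha_m$ occur over $K$. The set $K_i$ of points of $K$ with type among
$\alpha_1,\dots,\alpha_i$ is closed. Suppose that a lift is defined near a compact
neighborhood $Y'$ of $Y\cup K_{i-1}$. The compact set $K'=K_i\setminus\mathrm{int}\,Y'$
consists of points of type $\alpha_i$. It suffices to extend the lift from $K'\cap Y'$
to $K'$.

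Near $K'$ the family is given by a map $(L_A)$ to $N_{\alpha_i}$. Write
$L_A(x)=p_A(x)+h_A(x)$, where $h_A(x)\in\RR^A$ is smooth and vanishes on $K'$. Near
$K'\cap Y'$, choose functions $\chi_A$ on the total space, equal to $1$ near the node of
$A$ and to $0$ near the other nodes. Replace each site $f_a$ by
\begin{equation}\label{eq:fold}
f_a-\sum_{A\ni a}\chi_A\,h_{A,a}(x).
\end{equation}
For $x$ close to $K'\cap Y'$, this change is small in fiberwise $C^2$. So the diagram
stays convex, by Lemma \ref{lem:stable}(a). It satisfies (L), because all its nodes lie
where some $\chi_A$ is identically $1$ and the others vanish. It is a lift of the family
$(p_A)$, which has constant type.

Extend this lift near $K'$ by Lemma \ref{lem:constant}. Extend the functions $\chi_A$ as
well, and add back the sum in \eqref{eq:fold}. By the same argument, the result is
admissible near $K'$. It lifts $(L_A)$ and agrees with the given lift near $K'\cap Y'$.
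Induction on $i$ finishes the proof. \qed

\begin{corollary}\label{cor:main}
For every $d$, the maps $\MM\xleftarrow{\ \sim\ }\BB\to\Xi$ define a homotopy class of
maps
\[
\bigsqcup_M B\Diff(M)\longrightarrow\Xi .
\]
For $d\le4$ it is a weak equivalence.
\end{corollary}

\begin{remark}
The hypothesis $d\le4$ enters only in filling the strata. A stratum of dimension $j$
requires a linear structure on a bundle of $(j-1)$-spheres, and in dimension four the
largest spheres which occur are 3-spheres.
\end{remark}

\section{Cobordisms and HTQFT}

\subsection{Manifolds with boundary}
Let $d\ge2$. Fix a closed $(d-1)$-manifold $P$ with an admissible diagram $f^P$ whose dual
is a triangulation $T$. Every $P$ has such a diagram: take one from Theorem
\ref{thm:diagrams} and add small generic constants to its sites. For $d\le4$, every
combinatorial triangulation $T$ arises in this way, by Theorem \ref{thm:smoothing}.

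Define $\Xi_T$ using marked complexes with boundary $T$; the links of simplices of $T$
are now balls. Proposition \ref{prop:cells} holds with the same proof. Let $\MM_P$ be the
sheaf of bundles of compact manifolds whose boundary is identified with $X\times P$. Its
components are the spaces $B\Diff_\dd(M)$. Let $\BB_P$ be the sheaf of such bundles with
an admissible diagram satisfying:
\begin{itemize}
\item[(B1)] on the boundary it is $f^P$, up to adding one function to all sites;
\item[(B2)] at each boundary point there is an outward vector on which all active $Df_a$
take the same negative value;
\item[(B3)] the simplices of $T$ have no centers.
\end{itemize}
By (B2), there are no multipliers on the boundary. Call a marked complex \emph{full} if
each piece meets the vertex set of $T$ in a simplex of $T$ or not at all.

\begin{thm}\label{thm:boundary}
The map $\BB_P\to\MM_P$ is soft. There is a dual complex map $\BB_P\to\Xi_T$, which is
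soft for $d\le4$. Both statements remain true if only full complexes are allowed.
\end{thm}

\begin{proof}
We describe the changes to the previous proofs. By a partition of unity, choose a field
$v$ near the boundary which satisfies (B2) and annihilates the differences of sites active
nearby.

\emph{Section \ref{sec:diagrams}.} Lemma \ref{lem:stable} preserves (B3) wherever it
preserved (U). In Lemma \ref{lem:centering}, $D\til F(v)\to DF(v)$ uniformly on the
boundary as $\hbar\to0$, so (B2) persists. The perturbations in Lemma \ref{lem:linear} and
\eqref{eq:fold} can be supported in the interior.

Let $B\in T$. Each component of $V_B$ meets $P$, by (B3), and $V_B\cap P$ is a disk. So
$V_B$ is connected. Let $\dd_+V_B$ be the union of the smaller strata in $V_B$. Choose
$\xi$ pointing inward along $\dd_+V_B$ and outward along $P$, with $\xi F<0$. Its flow
identifies $\dd_+V_B$ with $V_B\cap P$. Thus $V_B$ is a cone over the disk $\dd_+V_B$,
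and the dual complex has boundary $T$.

\emph{Theorem \ref{thm:diagrams}.} The flow of $v$ gives a collar, with outward coordinate
$r$, in which $f_a=f^P_a+\phi$ and $\dd_r\phi<0$. Extend the collar and $\phi$ near $K$. The
old sites are now defined on all of $M$ over $X_0$, and on the collar elsewhere.

Subtract from $\phi$ a function nondecreasing in $r$, which vanishes near $Y$ and on the
inner half of the collar. Take it very large near $P$ outside a small neighborhood of $Y$.
This creates no multipliers. We can now choose $\tau$ so that:
\begin{itemize}
\item $\tau>\max F+1$ near $Y$, and $\tau>F+1$ near $P$ for all parameters;
\item outside a compact subset of the interior of $X_0$, we have $\tau<F-1$ away from the
outer half of the collar.
\end{itemize}
The new sites are inactive near $P$, and Steps 1--5 apply, with $X_0\times M$ enlarged by
the collar. Over $X_0$, Lemma \ref{lem:stable}(b) gives (B3). Elsewhere, an active set $B$
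of old sites is a simplex of $T$. A center of $B$ would have a bounded multiplier whose old
coefficients have sum at least $1$. Evaluating $D\ell_\lambda=0$ on $\dd_r$ would give
$|\dd_r\phi|\le C\ep$, which is false for small $\ep$. No new active sets consisting of old
sites are created, so fullness is preserved.

\emph{Theorem \ref{thm:smoothing}.} Only the filling of a stratum $B\in T$ changes. Now
$\Sigma$ is a bundle of $(j-1)$-disks close to $\dd_+V_B$. Its boundary encloses a disk
$\Sigma'\subset V_B\cap P$. The flow of $\xi$ gives a germ of a diffeomorphism
$\Sigma\to\Sigma'$ along the boundary, and near $Y$ it gives an actual diffeomorphism. Since
$j-1\le3$, the space of extensions of such a germ is nonempty and contractible. Choose an
extension near $K$, and fill in the region between $\Sigma$ and $\Sigma'$ by flow lines
joining corresponding points. Extend $F$ with $\xi F<0$. Thicken as before, using along
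$\Sigma'$ a tubular neighborhood for the diagram $f^P$. Then $\xi$ verifies (B2), and no
center is created.
\end{proof}

The label set $\NN$ may be replaced throughout by any infinite subset containing the
vertices of $T$. Two full complexes can be glued along a common union $T_0$ of boundary
components, provided that they share no other labels.

\begin{proposition}\label{prop:gluing}
Under the maps $\MM_P\to\Xi_T$ of Theorem \ref{thm:boundary}, gluing of smooth manifolds
corresponds, up to homotopy, to gluing of full marked complexes.
\end{proposition}

\begin{proof}
Choose collars as above, with boundary at $r=0$. Change $\phi$ on both sides so that it
equals $c+r^2$ near $r=0$ and still has $\dd_r\phi<0$ for $r<0$. Here $c$ is a sufficiently
negative function of the parameter. These choices extend in families, so forgetting them is
a soft map. They do not change the dual complexes.

The two diagrams now glue. The only new multipliers are those of $f^P$, at $r=0$, and they
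satisfy (H). Each simplex of $T_0$ acquires exactly one center. By fullness, any other set of
sites is active on at most one side. So the glued diagram is admissible, and its dual is the
glued complex.
\end{proof}

\begin{example}\label{ex:balls}
By Hatcher's theorem, the component of $\Xi$ containing the triangulated 3-spheres is
$BO(4)$. Likewise, the component of $\Xi_T$ containing a triangulated 3-ball is contractible.
For a closed hyperbolic 3-manifold $M$ the component is $K(\mathrm{Isom}(M),1)$, by
\cite{Gabai}.

Now let $d=4$ and $|A|=5$. On the unit ball of $\TT^A$, the sites $u_a+\ep|u|^2$ form an
admissible diagram for small $\ep$, with boundary diagram $(u_a)$. Its dual is a single
4-simplex. So the component of the 4-simplex in $\Xi_{\dd\Delta^4}$ is $B\Diff_\dd(D^4)$.
Watanabe \cite[Theorem 1.1]{Watanabe} proved that this space has nonzero rational homotopy
groups in degrees $2$, $5$ and $9$, among others. In contrast, $B\mathrm{PL}_\dd(D^4)$ is
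contractible by the Alexander trick. Although each Pachner move is a PL operation, in
dimension four the Pachner complex classifies smooth families.
\end{example}

\subsection{HTQFT on the Pachner complex}
The following definition adapts the $\widehat A_\infty$ algebras of \cite{BLM} to our local
cells. Let $(\VV,Q)$ be a finite-dimensional cochain complex over a field. Let $g$ be a
nondegenerate, $Q$-invariant, graded symmetric pairing on $\VV$ of degree zero. Assign to each
local cell $e$ of a piece $A$ a tensor $c_e$ of degree $-\dim e$, with one input from $\VV$ for
each facet of $A$. The tensor should depend only on the order type of $e$. For a product of
local cells put
\begin{equation}\label{eq:Z}
Z\Big(\prod_Ae_A\Big)=\Big\langle\bigotimes_Ac_{e_A},\
\bigotimes_{\text{interior facets}}g^{-1}\Big\rangle,
\end{equation}
with Koszul signs. We call the $c_e$ an \emph{$\SP_d$ algebra} if $Qc_e=-Z(\dd e)$ for every
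local cell $e$. Let $\mathcal H_T$ be the tensor product of copies of $\VV^*$ over the
top-dimensional simplices of $T$.

\begin{corollary}\label{cor:htqft}
An $\SP_d$ algebra defines a cochain $Z\in C^\bullet(\Xi_T;\mathcal H_T)$ satisfying
$(\delta+Q)Z=0$. For every compact smooth $d$-manifold $M$ with boundary $P$, it gives a class
\[
[Z]\in\prod_{k\ge0}H^k\big(B\Diff_\dd(M);H_Q^{-k}(\mathcal H_T)\big).
\]
Gluing of cobordisms corresponds to contraction of these classes. For $d\le4$, the class $[Z]$
determines the cochain $Z$ on the component of $M$ up to a $(\delta+Q)$-exact term.
\end{corollary}

\begin{proof}
By Proposition \ref{prop:cells}, the boundary of a product cell is given by the Leibniz rule.
So is the action of $Q$ on \eqref{eq:Z}. This gives the equation. Formula \eqref{eq:Z} is
visibly compatible with gluing. The remaining statements follow from Theorem
\ref{thm:boundary} and Proposition \ref{prop:gluing}.
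\end{proof}

\subsection{Questions}
\begin{enumerate}[(i)]
\item Is the map of Corollary \ref{cor:main} an equivalence for $d=5$? The proof given here
would need linear structures on bundles of 4-spheres.
\item Can the spaces $R_A$ be replaced by their sets of chambers, for a suitable class of
configurations, when $d=3$ or $4$?
\item We have not constructed $\SP_d$ algebras with nonzero higher classes. Is there an $\SP_4$
algebra which detects Watanabe's class in $\pi_2\Xi_{\dd\Delta^4}$?
\end{enumerate}

\end{document}
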